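# Local circle symmetries and minimal graph manifolds in $\mathbb S^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge2$, we embed infinitely many closed irreducible $3$-manifolds with exactly $k$ JSJ pieces as minimal hypersurfaces of the unit sphere $\mathbb S^4$. To our knowledge, these are the first prime examples that are not Seifert fibered, and the first examples whose underlying manifold admits no circle action. The proof applies the reduction by a suspended weighted Hopf action locally, with different weights in different regions of the sphere.

## 1. Introduction

By a theorem of Lawson [La], every closed orientable surface occurs as an embedded minimal surface of $\mathbb S^3$. One dimension higher, little is known about the possible topologies. Hsiang [Hs3] drew attention to this in 1993, when the known types were $S^3$, $S^1\times S^2$, $T^3$ and $SO(3)/\mathbb Z_2^2$. We state his problem in the form it takes in [Wa].

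**Question 1.1** (Realization problem). Which closed $3$-manifolds admit a minimal embedding into $\mathbb S^4$?

In $\mathbb S^4$, the constructions by ordinary differential equations [Hs1, Hs2, CS, LW] stay within the above list. Connected sums of copies of $S^1\times S^2$ were obtained by Kapouleas–Zou [KZ] and Ko [Ko]. Wang–Wang–Zhou [WWZ] used the suspended Hopf action to turn the search for hypersurfaces into a problem about surfaces in a three-dimensional orbit space, where the topology can be controlled. With weighted versions of this action, T. Wang [Wa] then found infinitely many irreducible types, all of them Seifert fibered.

Each of these manifolds carries a circle action, and each prime one is Seifert fibered. For a method based on a continuous symmetry this is unavoidable. A basic case of Question 1.1 is therefore whether these two properties hold for all embedded minimal hypersurfaces of $\mathbb S^4$. We show that both fail.

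**Theorem 1.2.** *For every integer $k\geq2$ there are infinitely many pairwise non-homeomorphic closed embedded minimal hypersurfaces $\Sigma\subset\mathbb S^4$, of volume less than $2\pi^3+1$, such that:*

1. *$\Sigma$ is an irreducible graph manifold whose JSJ decomposition has exactly $k$ pieces;*
2. *$\Sigma$ is not Seifert fibered and carries none of Thurston's eight geometries;*
3. *$\Sigma$ admits no nontrivial smooth circle action. In particular, its isometry group is finite.*

**Remark 1.3.** This does not answer Question 1.1 in full. In particular, we do not decide whether a closed hyperbolic $3$-manifold embeds minimally in $\mathbb S^4$.

### 1.1. Desingularization along two circle actions

The torus $T=(\mathbb R/2\pi\mathbb Z)^2$ acts on $\mathbb S^4=\{(t,z_1,z_2)\in\mathbb R\times\mathbb C^2: t^2+|z_1|^2+|z_2|^2=1\}$ by rotating $z_1$ and $z_2$. Given $\kappa>0$ and a large integer $m$, put

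$$n=\lfloor\kappa m\rfloor,\qquad \xi_1=(m,m+1),\qquad \xi_2=(n,-n-1),\qquad K_i=\{\theta\in T:\ \xi_i\cdot\theta=0\}. \tag{1.1}$$

The circles $K_1,K_2$ act by suspended weighted Hopf actions. We call a $T$-invariant minimal hypersurface *nondegenerate* if it has no nonzero $T$-invariant Jacobi field.

**Theorem 1.4.** *Let $N_1,N_2\subset\mathbb S^4$ be closed, embedded, nondegenerate $T$-invariant minimal hypersurfaces. Suppose they meet transversally along orbits $O_1,\dots,O_d$ on which $|z_1|=|z_2|\neq0$. Fix any coloring $c:\{1,\dots,d\}\to\{1,2\}$.*

*Then for every $\kappa>0$ outside a countable set and all large $m$, there is a closed embedded minimal hypersurface $\Sigma_m\subset\mathbb S^4$ isotopic to the hypersurface $M_m$ of Section 3.1. The latter is obtained from $N_1\cup N_2$ by replacing a neighborhood of each $O_j$ with a $K_{c(j)}$-invariant copy of $(\text{four-holed sphere})\times S^1$. Moreover, $\operatorname{Vol}(\Sigma_m)\to\operatorname{Vol}(N_1)+\operatorname{Vol}(N_2)$.*

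Near $O_j$ we follow [WWZ, Wa] and work with a surface in $\mathbb S^4/K_{c(j)}$. There the crossing occurs along a short circle, and we resolve it with one period of a Scherk tower. When both colors occur there is no global circle symmetry, so the min-max theory of [WWZ] does not apply and we glue instead.

**Remark 1.5.** Desingularization by Scherk towers is due to Kapouleas [Ka] and Traizet [Tr]; see [KW] for a construction in $\mathbb S^3$. The blow-up proof of a uniform linear estimate is a standard device.

The additional difficulty here is that the product of a tower with a line has bounded Jacobi fields oscillating along the line. Such fields cause resonances, as in [MMP]. We avoid them by keeping the symmetry group $K_1\cap K_2$. After rescaling, it converges to a lattice whose shape is governed by the free parameter $\kappa$.

### 1.2. Outline

Section 2 collects facts about the group actions and Scherk towers. In Section 3 we build approximate solutions and estimate their mean curvature. In Section 4 we invert the linearized operator and prove Theorem 1.4. Section 5 shows that infinitely many of Hsiang's invariant hypersurfaces are nondegenerate. Section 6 identifies the topology and proves Theorem 1.2.

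## 2. Preliminary

### 2.1. Group actions

Put $x=|z_1|$ and $y=|z_2|$. The orbit space of $T$ is the lune $Q=\{(t,x,y)\in\mathbb S^2:x,y\ge0\}$. Over its interior, the round metric is

$$g=g_Q+x^2d\theta_1^2+y^2d\theta_2^2 .$$

A $T$-invariant hypersurface is the preimage of a *profile curve* in $Q$. It is minimal exactly when this curve is a geodesic of $x^2y^2g_Q$ [HL].

For $\xi=(a,b)$, the $g$-length of the one-form $\xi\cdot d\theta$ is the function $|\xi|=(a^2/x^2+b^2/y^2)^{1/2}$ on $Q$.

Set $h=1/m$ and $\Gamma=K_1\cap K_2$. The characters of $T$ that are trivial on $\Gamma$ form the lattice $\mathbb Z\xi_1+\mathbb Z\xi_2$. Since $h\xi_1\to(1,1)$ and $h\xi_2\to(\kappa,-\kappa)$, there are constants $c_0,C>0$ such that

$$\text{nonzero vectors of }\mathbb Z\xi_1+\mathbb Z\xi_2\text{ have Euclidean length}\ge c_0/h,\quad\text{and }\Gamma\text{ is }Ch\text{-dense in }T. \tag{2.1}$$

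Let $G$ be the finite group generated by $\Gamma$ and the conjugation $\theta\mapsto-\theta$. Below, constants never depend on $m$.

### 2.2. Scherk towers

For $\beta\in(0,\pi/2)$, Scherk's singly periodic minimal surface in $\mathbb R^3$ is

$$\mathcal S_\beta=\Big\{\cos^2\beta\,\cosh\frac X{\cos\beta}-\sin^2\beta\,\cosh\frac Y{\sin\beta}=\cos z\Big\}.$$

We regard $z$ as defined modulo $2\pi$. The following facts are classical [Kar].

- $\mathcal S_\beta$ is embedded. Its Gauss map $\nu$ is a conformal diffeomorphism onto $\mathbb S^2$ minus four points.
- Outside a compact set, $\mathcal S_\beta$ consists of four *wings*, which we number cyclically. They are graphs over the half-planes spanned by the $z$-direction and the rays in the directions $(\pm\cos\beta,\pm\sin\beta)$.
- If $\varsigma$ is the coordinate along the ray, the $i$-th wing has height $b_i+f_i(\varsigma,z)$. Here $b_i$ is constant, and $f_i$ and all its derivatives are $O(e^{-\varsigma})$.

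The limiting normals $\nu_i$ of the wings are horizontal. They satisfy $\nu_3=-\nu_1$ and $\nu_4=-\nu_2$, and $\nu_1,\nu_2$ are independent.

Mark points $o_1=(X_0,0,0)$ and $o_2=(0,Y_0,\pi)$ of $\mathcal S_\beta$. The normals at these points are parallel to the $X$-axis and the $Y$-axis respectively.

Let $L_{\mathcal S}=\Delta+|A|^2$. The set $\mathcal E_\beta$ of $\lambda>0$ for which $L_{\mathcal S}f=\lambda f$ has a nonzero $L^2$ solution is countable, since eigenfunctions for distinct eigenvalues are orthogonal.

**Lemma 2.1.** *Let $\omega>0$ satisfy $l^2\omega^2\notin\mathcal E_\beta$ for all integers $l\ge1$. Let $u$ be a function on $\mathcal S_\beta\times(\mathbb R/2\pi\mathbb Z)$, with last coordinate $z'$, that is invariant under $(z,z')\mapsto(-z,-z')$. Suppose that $\nabla^2u$ decays exponentially along the wings and that*

$$L_{\mathcal S}u+\omega^2\partial_{z'}^2u=0.$$

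*Then:*

1. *$u$ is independent of $z'$;*
2. *on the $i$-th wing, $\partial_\varsigma u$ converges exponentially to a constant $a_i$, and $a_1=a_3$, $a_2=a_4$;*
3. *if all $a_i$ vanish and $u(o_1)=u(o_2)=0$, then $u=0$.*

*Proof.* For $l\ne0$, the $l$-th Fourier coefficient of $u$ in $z'$ decays exponentially, because $\partial^2_{z'}u$ does. It solves $L_{\mathcal S}u_l=l^2\omega^2u_l$, so it vanishes. This proves (1), and it follows that $u$ is even in $z$.

Integrating the Hessian shows that on the $i$-th wing $\nabla u$ converges exponentially to $a_i\partial_\varsigma$, and $u=a_i\varsigma+O(1)$. Green's identity for $u$ and the Jacobi field $\nu\cdot e$, with $e\in\mathbb R^3$ arbitrary, gives $\sum a_i\nu_i=0$. This proves (2).

If all $a_i$ vanish, then $u$ is bounded. As in [MR], transplant $u$ to $\mathbb S^2$ by the Gauss map. It solves $\Delta u+2u=0$ and extends across the punctures, so $u=\nu\cdot e$ for some $e$. Evenness in $z$ makes $e$ horizontal, and the conditions at $o_1,o_2$ give $e=0$. ∎

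## 3. Approximate solutions

Throughout Sections 3 and 4 we assume the hypotheses of Theorem 1.4.

### 3.1. Construction

Let $p_j\in Q$ be the image of $O_j$. Around the points $p_j$ choose disjoint charts $\{w\in\mathbb R^2:|w|<3s_0\}$ that avoid $\partial Q$. We require that $p_j=0$, that $g_Q(0)=|dw|^2$, and that the two profile curves are the lines spanned by $(\cos\beta_j,\pm\sin\beta_j)$.

Fix $\kappa$ such that

$$l^2\kappa^{\pm2}\notin\mathcal E_{\beta_j}\qquad\text{for all } j\text{ and all integers }l\ge1. \tag{3.1}$$

This excludes only countably many values.

In the $j$-th chart, write $\xi=\xi_{c(j)}$, let $\xi'$ be the other vector in (1.1), and set

$$\varepsilon=\varepsilon_j=1/|\xi|(p_j),\qquad z=\xi\cdot\theta,\qquad z'=\xi'\cdot\theta .$$

The ratio $\varepsilon_j/h$ has a positive limit. Consider the $K_{c(j)}$-invariant hypersurface

$$\{(w,\theta):\ (w/\varepsilon,\ \xi\cdot\theta)\in\mathcal S_{\beta_j}\}. \tag{3.2}$$

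It is minimal for the flat metric obtained by freezing the coefficients of $g$ at $p_j$. Indeed, for that metric the map $(w,\theta)\mapsto(w/\varepsilon,z)$ is locally a multiple of an orthogonal projection.

Outside a core of width $O(h)$, the hypersurface (3.2) consists of four graphs over $N_1\cup N_2$. Multiply their heights by a fixed cutoff function of the ray coordinate, equal to $1$ on $[0,s_0]$ and to $0$ on $[2s_0,\infty)$. Continue by $N_1\cup N_2$ outside the charts. The result is a closed embedded $G$-invariant hypersurface $M=M_m$, with a $G$-invariant unit normal $\nu$.

Since $x=y$ at $p_j$, the functions $(w/\varepsilon,z,z')$ are coordinates on the quotient by $\Gamma$ in which

$$\varepsilon^{-2}g\ \longrightarrow\ dX^2+dY^2+dz^2+\omega^{-2}dz'^2,\qquad \omega\in\{\kappa,\kappa^{-1}\}, \tag{3.3}$$

smoothly on compact sets. In these coordinates, $M/\Gamma$ is $\mathcal S_{\beta_j}\times(\mathbb R/2\pi\mathbb Z)$ near $O_j$. We call $(o_1,0)$ and $(o_2,0)$ the *marked points*; there are $2d$ of them in total.

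### 3.2. Weighted norms

Let $s\geq0$ be a $T$-invariant function that equals $|w|$ where $|w|\le2s_0$ and is smooth and positive elsewhere. Put

$$E=e^{-\sigma s/h},\qquad \rho=1+h^{-1}E .$$

We fix $\sigma>0$ so small that, for large $m$, we have $3\sigma\le h/\varepsilon_j$ for all $j$ and

$$\Delta_N\rho\le\tfrac12c_0^2h^{-2}\rho\quad\text{on }N\setminus\textstyle\bigcup O_j,\qquad\text{where } N=N_1\sqcup N_2 . \tag{3.4}$$

Note that $(h+s)E\le Ch$.

For a large fixed $R_0$, we call the part of $M$ lying over $N\cap\{s\ge R_0h\}$ the *wings*. We identify the wings $G$-equivariantly with this subset of $N$. The identification changes $s$ by $O(h)$, and hence changes the weights by bounded factors.

The height $\phi$ of the wings and the second fundamental form $A$ of $M$ satisfy

$$|\phi|\le Ch,\qquad|\nabla^l\phi|\le C_l(h+h^{1-l}E^3)\ \ (l\geq1),\qquad |\nabla^lA|\le C_l(1+h^{-1-l}E^3)\ \ (l\ge0). \tag{3.5}$$

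In particular, $(M,h^{-2}g)$ has uniformly bounded geometry, so the interior Schauder estimates hold uniformly on balls of radius $h$.

For a tensor $F$, let $|F|_q=\sup|F|+h^{1/2}[F]_{1/2}$, where both terms are taken over the ball $B_h(q)\subset M$. Define

$$\|f\|_{\mathcal Y}=\sup_q\frac{|f|_q}{\rho(q)},\qquad \|u\|_{\mathcal X}=\sup_q\Big(\frac{|u|}{h+s}+|\nabla u|+\frac{|\nabla^2u|_q}{\rho}\Big).$$

Here $\mathcal Y$ is the space of $G$-invariant $C^{0,1/2}$ functions on $M$. The space $\mathcal X$ consists of the $G$-invariant $C^{2,1/2}$ functions that vanish at the marked points.

### 3.3. The mean curvature operator

We also allow the cores to move. To $v=(v_j)\in\bigoplus_jT_{p_j}Q\cong\mathbb R^{2d}$ we assign, linearly, a vector field $V$ on $Q$ supported in the charts, with

$$V(p_j)=v_j,\qquad \nabla V(p_j)=-v_j(\log|\xi_{c(j)}|)\,\mathrm{Id}. \tag{3.6}$$

We take $V$ to be a fixed cutoff times an affine field in each chart. The assignment then converges smoothly as $m\to\infty$. Lift $V$ horizontally to $\mathbb S^4$, and let $\Phi_v$ be its time-one flow.

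Let $\mathcal H(v,u)$ be the mean curvature of the immersion

$$q\mapsto\Phi_v\big(\cos u\cdot q+\sin u\cdot\nu(q)\big).$$

With the appropriate sign convention,

$$D\mathcal H(0,0)(v,u)=Lu+Pv,\qquad L=\Delta+|A|^2+3,$$

where $P$ is linear. Write $L_N$ for the Jacobi operator of $N$.

**Lemma 3.1.** *For large $m$ the following hold.*

1. *$\|\mathcal H(0,0)\|_{\mathcal Y}\le Ch$.*
2. *$|Pv|_q\le C|v|$ for all $q\in M$.*
3. *On a ball of fixed radius about the origin, $\mathcal H:\mathbb R^{2d}\times\mathcal X\to\mathcal Y$ is smooth and $\|D^2\mathcal H\|\le C$.*
4. *On the wings, $|(L-L_N)u|_q\le C(h+E)\rho\,\|u\|_{\mathcal X}$.*

*Proof.* Where $s\geq s_0$, the hypersurface $M$ is $O(h)$-close to $N$ in every $C^l$, so (1) and (2) are clear there.

Where $s\le s_0$, use the coordinates $(w,\theta)$. Let $\nu_0,A_0$ be the Euclidean normal and second fundamental form of (3.2). The mean curvature in a metric $g$ has the form

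$$\mathcal A(g,\nu_0)[A_0]+\mathcal B(g,\partial g,\nu_0), \tag{3.7}$$

where $\mathcal A,\mathcal B$ are smooth and the first term is linear in $A_0$. We have $|A_0|_q\le Ch^{-1}E^3$.

(1) The first term of (3.7) vanishes when $g$ is frozen at $p_j$. Its norm is therefore at most $C(h+s)h^{-1}E^3\le CE$.

The second term is bounded, which suffices on the core. It vanishes on $N$, because $N$ is minimal and is flat in these coordinates. By (3.5), it is thus $O(h+E)$ on the wings. Since $h+E=h\rho$, this proves (1).

(2) The function $Pv$ is the derivative of (3.7) in the direction $\dot g=\mathcal L_Vg$. The term $\mathcal B$ contributes $O(|v|)$. In the first term, freezing $g$ and $\dot g$ at $p_j$ costs at most $C|v|(h+s)h^{-1}E^3\le C|v|$.

By (3.6), $\dot g(p_j)$ is the derivative at $\tau=0$ of the flat metrics

$$\Big(\frac{|\xi|(0)}{|\xi|(\tau v_j)}\Big)^2|dw|^2+x(\tau v_j)^2d\theta_1^2+y(\tau v_j)^2d\theta_2^2 .$$

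For each of these, $(w,\theta)\mapsto(w/\varepsilon,z)$ is again locally a multiple of an orthogonal projection. So (3.2) is minimal for all of them, and the frozen term vanishes.

(3) Differentiating the immersion twice gives

$$\mathcal H(v,u)=F_0+F_1*A+F_2*\nabla^2u+F_3*(u\nabla A).$$

Here $*$ denotes a contraction, and the $F_i$ are smooth functions of $(v,q,T_qM,u,uA,\nabla u)$. Their derivatives are uniformly bounded as long as $v$, $u$, $uA$ and $\nabla u$ are small. By (3.5),

$$|u|_q+|uA|_q+|\nabla u|_q\le C\|u\|_{\mathcal X},\qquad |\nabla^2u|_q+|u\nabla A|_q\le C\rho\|u\|_{\mathcal X},\qquad |A|_q\le C\rho .$$

Since $|\cdot|_q$ is an algebra norm, (3) follows.

(4) By (3.5), the coefficients of $L-L_N$ of orders two, one and zero are respectively

$$O(h+E^3),\qquad O(h+h^{-1}E^3),\qquad O(h+h^{-2}E^3)$$

in the norm $|\cdot|_q$. Multiply these by $\rho$, $1$ and $h+s$ respectively. ∎

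## 4. The linearized problem

**Proposition 4.1.** *For large $m$, the map $(v,u)\mapsto Lu+Pv$ is an isomorphism from $\mathbb R^{2d}\times\mathcal X$ onto $\mathcal Y$, and*

$$|v|+\|u\|_{\mathcal X}\le C\|Lu+Pv\|_{\mathcal Y}.$$

*Proof.* The operator $L$ has index zero on $G$-invariant functions. We have imposed $2d$ independent conditions and added $2d$ variables, so the index is still zero. It is therefore enough to prove the estimate.

Suppose it fails. Then along a sequence $m\to\infty$ there are $(v,u)$ with

$$|v|+\|u\|_{\mathcal X}=1,\qquad \|Lu+Pv\|_{\mathcal Y}\to0 .$$

We pass to subsequences freely. In particular, $V$ converges to a vector field $V_\infty$.

**Step 1.** *The limits at the cores.*

In the coordinates of (3.3), the functions $u/\varepsilon_j$ are locally bounded in $C^{2,1/2}$. They converge in $C^2_{\rm loc}$ to a function $\tilde u_j$ on $\mathcal S_{\beta_j}\times(\mathbb R/2\pi\mathbb Z)$.

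The bound $|\nabla^2u|\le\rho$ shows that $\nabla^2\tilde u_j$ decays exponentially. By Lemma 3.1(2), $\varepsilon_jLu\to0$. Hence

$$L_{\mathcal S}\tilde u_j+\omega^2\partial_{z'}^2\tilde u_j=0.$$

In view of (3.1), Lemma 2.1 applies. It gives slopes $a_1=a_3$ and $a_2=a_4$ at each core.

**Step 2.** *All limits vanish.*

On compact subsets of $N\setminus\bigcup O_j$, the functions $u$ are bounded in $C^2$. They converge in $C^1$ to a function $u_\infty$ with $|u_\infty|\le Cs$. By (2.1), $u_\infty$ is $T$-invariant.

On these sets $M$ converges smoothly to the minimal hypersurface $N$, so $Pv\to L_N\langle V_\infty,\nu\rangle$. Thus the normal field

$$J=V_\infty^\perp+u_\infty\nu$$

is a Jacobi field away from the orbits $O_j$.

Integrating the bound on $\nabla^2u$ along a wing gives, for $R\ge R_0$ and $\delta<s_0$,

$$\big|\nabla u(s,\theta)-\nabla u(Rh,\theta)\big|\le C\int_{Rh}^{\delta}\rho\,ds\le C(\delta+e^{-\sigma R})\qquad (Rh\le s\le\delta). \tag{4.1}$$

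Let $m\to\infty$, and then let $R\to\infty$ and $\delta\to0$. We find that $\partial_su_\infty\to a_i$ as $s\to0$ on the $i$-th wing.

On opposite wings, the directions $\partial_s$ are opposite, the normals $\nu$ are opposite, and the slopes $a_i$ agree. Hence $u_\infty\nu$ is $C^1$ across $O_j$ on each of $N_1$ and $N_2$. It follows that $J$ is a smooth invariant Jacobi field on each $N_i$, and nondegeneracy gives $J=0$.

At $p_j$, this says that $V_\infty$ is tangent to two transversal curves. So $V_\infty(p_j)=0$, that is, $v\to0$. Consequently $u_\infty=0$ and all $a_i$ vanish. Lemma 2.1(3) now gives $\tilde u_j=0$.

**Step 3.** *The first-order terms.*

By Step 2, $\nabla u\to0$ uniformly on $\{s\le Rh\}$ and on $\{s\ge\delta\}$, for any fixed $R$ and $\delta$. Together with (4.1), this gives $\sup|\nabla u|\to0$.

Since $u=o(h)$ on the cores, integration gives $\sup|u|/(h+s)\to0$.

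By the Schauder estimates, also $|\nabla^2u|_q/\rho\to0$ uniformly on $\{s\le Rh\}$ for every fixed $R$.

**Step 4.** *The Hessian on the wings.*

Fix $R>R_0$ and regard $u$ as a function on $N\cap\{s\ge Rh\}$. Put $F=\Delta_Nu$. By Lemma 3.1(2),(4) and the previous steps,

$$|F|_q\le\eta\rho,\qquad \eta=Ce^{-\sigma R}+o(1).$$

Here $C$ is independent of $R$, and $o(1)$ refers to $m\to\infty$ with $R$ fixed. Write $u=\bar u+u^\circ$, where a bar denotes the average over $T$.

*The average.* In the arclength of the profile curve,

$$(xy\,\bar u')'=xy\,\bar F,$$

and the eigenvalues of $\nabla^2\bar u$ are $\bar u''$, $\bar u'x'/x$ and $\bar u'y'/y$. Away from $\partial Q$, they are bounded by $C\eta\rho$, because $\bar u'=o(1)$.

Near an end of the curve where $y=0$, integrating from that end gives $|\bar u'|\le C\eta y$, and the same bound follows. The ends where $x=0$ are treated alike.

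Now apply the Schauder estimate to $\bar u$ minus its affine Taylor polynomial in normal coordinates, on balls of radius $2h$. This gives $|\nabla^2\bar u|_q\le C\eta\rho$.

*The remainder.* Let $\psi$ be the square root of the $T$-average of $(u^\circ)^2$. By (2.1), all frequencies of $u^\circ$ have length at least $c_0/h$. Since $x,y\le1$,

$$\overline{|\nabla u^\circ|^2}\ge|\nabla\psi|^2+c_0^2h^{-2}\psi^2 .$$

Averaging $\frac12\Delta_N(u^\circ)^2$ over $T$, we obtain

$$\Delta_N\psi\ge c_0^2h^{-2}\psi-\eta\rho\qquad\text{wherever }\psi>0 .$$

On the singular orbits this holds by continuity. On the boundary $\{s=Rh\}$ we have $\psi=o(h)=o(h^2\rho)$. By (3.4) and the maximum principle, $\psi\le C\eta h^2\rho$.

Since $\Gamma$ is $Ch$-dense and $u^\circ$ is $\Gamma$-invariant, there is $C'$ such that

$$\int_{B_{2h}(q)}(u^\circ)^2\le\int_{\theta\cdot B_{C'h}(q)}(u^\circ)^2\qquad\text{for every }\theta\in T.$$

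Averaging over $\theta$ bounds the left side by $Ch^3(\eta h^2\rho)^2$. The interior Schauder estimate, with the $L^2$ norm as its lower-order term, then gives $|\nabla^2u^\circ|_q\le C\eta\rho$.

These bounds hold where $s\ge(R+C)h$. Combining them with Step 3, we obtain

$$\limsup\big(|v|+\|u\|_{\mathcal X}\big)\le Ce^{-\sigma R}.$$

For large $R$ this contradicts the normalization. ∎

*Proof of Theorem 1.4.* By Lemma 3.1(1),(3) and Proposition 4.1, the contraction mapping principle gives a solution of $\mathcal H(v,u)=0$ with $|v|+\|u\|_{\mathcal X}\le Ch$. The resulting immersion is minimal, hence smooth.

There is $c_1>0$ such that the normal segments of $M$ of length $c_1(h+s)$ are pairwise disjoint. On $\{s\le Rh\}$, this follows from the embeddedness of the Scherk tower. On the wings, it holds because they are graphs with $|A|\le C/s$ whose mutual distance is at least a fixed multiple of $s$.

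Since $|u|\le Ch(h+s)$, the graph of $u$ is embedded and isotopic to $M$. The same is true of its image $\Sigma_m$ under $\Phi_v$.

Finally, $\Sigma_m$ converges to $N$ in $C^1$ away from the orbits $O_j$, and its volume in $\{s\le\delta\}$ is at most $C(\delta+h)$. This gives the convergence of the volumes. ∎

## 5. Nondegenerate invariant hypersurfaces

Use coordinates $(\tau,\varphi)\in\mathbb R\times[-\frac\pi4,\frac\pi4]$ on $Q$ minus its two vertices, given by

$$t=\tanh\tau,\qquad x+iy=\operatorname{sech}\tau\; e^{i(\varphi+\pi/4)} .$$

The hypersurface over a graph $\varphi(\tau)$ has volume

$$2\pi^2\int\operatorname{sech}^3\tau\,\cos2\varphi\,\sqrt{1+\varphi'^2}\,d\tau. \tag{5.1}$$

It is minimal exactly when

$$\varphi''=(1+\varphi'^2)(-2\tan2\varphi+3\tanh\tau\;\varphi'). \tag{5.2}$$

The hypersurfaces below and the spiral used to find them are due to Hsiang [Hs1, Hs2]. We include the argument because we also need nondegeneracy.

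**Proposition 5.1.** *There is a sequence of closed, embedded, nondegenerate $T$-invariant minimal hypersurfaces with the following properties. Each profile is a graph $\varphi(\tau)$ over a compact interval, with endpoints on the sides $\varphi=\pm\pi/4$, and all zeros of $\varphi$ are simple. Along the sequence, the number of zeros tends to infinity and the volume tends to $\pi^3$.*

*Proof.* **Step 1.** *Shooting from a side.*

Near the side $r:=\varphi+\pi/4=0$, write the profile as $\tau(r)$ and put $p=\tau_r/\sqrt{1+\tau_r^2}$. The equation becomes

$$(p\sin2r)_r=-3\tanh\tau\,\sqrt{1-p^2}\,\sin2r .$$

Integrate it from $r=0$ with $\tau(0)=a<0$ and $p(0)=0$. This is a contraction problem for small $r$. Its solution depends smoothly on parameters and generates a smooth minimal solid torus. We have $\tau_r>0$ for small $r>0$, so the profile becomes a graph $\varphi_a(\tau)$.

Along solutions of (5.2),

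$$\frac d{d\tau}\log\frac{\cos2\varphi}{\sqrt{1+\varphi'^2}}=-3\tanh\tau\;\varphi'^2 . \tag{5.3}$$

Hence $Z_a=(\varphi_a,\varphi_a')$ exists on $(a,0]$, with $|\varphi_a|<\pi/4$.

The function $\tanh(a+\varsigma)$ is smooth in $(\varsigma,e^{2a})$ up to $e^{2a}=0$. So, as $a\to-\infty$,

$$Z_a(a+\varsigma)\to Z_*(\varsigma),\qquad (\partial_aZ_a)(a+\varsigma)\to-Z_*'(\varsigma) \tag{5.4}$$

locally uniformly in $\varsigma>0$. Here $Z_*$ is the corresponding solution of the autonomous equation in which $\tanh\tau$ is replaced by $-1$.

By (5.3) and LaSalle's principle, $Z_*(\varsigma)\to0$ as $\varsigma\to\infty$. By uniqueness, $Z_*$ never vanishes.

**Step 2.** *A spiral.*

Near $Z=0$, equation (5.2) reads

$$Z'=B(\tau)Z+O(|Z|^3),\qquad B(\tau)=\begin{pmatrix}0&1\\-4&3\tanh\tau\end{pmatrix}.$$

The matrix $B_0=B(-\infty)$ has eigenvalues $-\frac32\pm i\mu$, where $\mu=\sqrt7/2$. In a suitable norm, $e^{B_0\tau}$ is $e^{-3\tau/2}$ times a rotation. Therefore the limit

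$$\mathbf c=\lim_{\varsigma\to\infty}e^{-B_0\varsigma}Z_*(\varsigma)$$

exists and is nonzero.

Since $B-B_0$ is integrable on $(-\infty,0]$, the system $Z'=BZ$ has a fundamental matrix $\Psi$ with $e^{-B_0\tau}\Psi(\tau)\to I$ as $\tau\to-\infty$. The matrix $e^{-B_0\tau}\Psi(\tau)$ and its inverse are bounded for $\tau\le0$.

Both $\Psi^{-1}Z_a$ and $\Psi^{-1}\partial_aZ_a$ solve linear systems whose coefficients are $O(|Z_a|^2)$. Fix a large $R$. For $a$ sufficiently negative, (5.4) and Gronwall's inequality give

$$|Z_a(\tau)|\le Ce^{-3(\tau-a)/2}\qquad\text{on }[a+R,0].$$

So both vectors change on this interval by a relative amount $O(e^{-3R})$. Evaluate them at $\tau=a+R$ using (5.4), and let $R\to\infty$. For $\Xi(a)=Z_a(0)$, we obtain

$$\Xi(a)=\Psi(0)e^{-B_0a}(\mathbf c+o(1)),\qquad \Xi'(a)=\Psi(0)e^{-B_0a}(-B_0\mathbf c+o(1)).$$

In other words, the components of $\Xi$ satisfy

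$$\Xi_i(a)=e^{3a/2}\big(A_i\cos(\mu a-\delta_i)+o(1)\big),\qquad i=1,2,$$

and this expansion may be differentiated once. Here $A_i\ne0$ and $\sin\delta\neq0$, where $\delta=\delta_1-\delta_2$.

Each $\Xi_i$ therefore has a sequence of simple zeros tending to $-\infty$. Up to sign and errors $o(1)$,

$$\frac{e^{-3a/2}\,\Xi_2'}{A_2}=\tfrac32\sin\delta+\mu\cos\delta\quad\text{at the zeros of }\Xi_1,$$

$$\frac{e^{-3a/2}\,\Xi_1'}{A_1}=\tfrac32\sin\delta-\mu\cos\delta\quad\text{at the zeros of }\Xi_2 .$$

These two numbers cannot both vanish. Hence there is a sequence of values $a\to-\infty$ at which one component of $\Xi$ vanishes and *neither* component of $\Xi'$ does.

**Step 3.** *Closing up.*

For such $a$, extend $\varphi_a$ to $[a,-a]$. Extend it as an odd function if $\varphi_a(0)=0$, and as an even function if $\varphi_a'(0)=0$. This gives a closed embedded minimal hypersurface.

Invariant Jacobi fields correspond to solutions $\dot\varphi$ of the linearization of (5.2) whose normal variations are regular at both ends. The map $\dot\varphi(\tau)\mapsto\dot\varphi(-\tau)$ preserves this space, so it suffices to consider even and odd solutions.

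By the Wronskian identity, the solutions that are regular at $\tau=a$ are the multiples of $\partial_a\varphi_a$. Its Cauchy data at $\tau=0$ are $\Xi'(a)$, and both components are nonzero. So no nonzero multiple is even or odd, which proves nondegeneracy.

The zeros of $\varphi_a$ are simple, by uniqueness for (5.2). Their number tends to infinity by (5.4), since $Z_*$ spirals into the origin.

Finally, the part of the profile over $[a,a+R]$ has bounded length in the $(\tau,\varphi)$-plane, and its weight in (5.1) tends to zero. Together with the bound on $Z_a$ in Step 2, this shows that the volume tends to $2\pi^2\int\operatorname{sech}^3\tau\,d\tau=\pi^3$. ∎

## 6. Minimal graph manifolds in $\mathbb S^4$

We use the following standard facts from $3$-manifold topology; see [AFW, Chapter 1] and [Sc].

- **(a)** A compact orientable Seifert manifold with nonempty boundary, whose base orbifold has negative Euler characteristic, is irreducible and has incompressible boundary. Its fibration is unique up to isotopy.
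- **(b)** Suppose a closed orientable manifold is glued from such pieces, and the fibers from the two sides of each gluing torus are not isotopic in that torus. Then the manifold is irreducible, and these tori form its JSJ decomposition. The manifold is neither Seifert fibered nor geometric.
- **(c)** A closed orientable $3$-manifold with a nontrivial circle action is Seifert fibered, or is a connected sum of lens spaces and copies of $S^1\times S^2$ [Ra].

*Proof of Theorem 1.2.* By Proposition 5.1, choose $N_1$ of volume less than $\pi^3+\frac14$ whose profile $\varphi$ has $d\ge k$ zeros. Let $N_2$ be its image under $z_1\leftrightarrow z_2$, which has profile $-\varphi$.

The two profiles meet exactly at the zeros of $\varphi$. There they cross transversally, and $x=y$. Number the crossings $p_1,\dots,p_d$ by increasing $\tau$. Consecutive crossings are joined by two arcs. From each of $p_1$ and $p_d$, one further arc runs to $\{x=0\}$ and one runs to $\{y=0\}$.

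Divide $\{1,\dots,d\}$ into $k$ nonempty blocks of consecutive integers, and color the blocks alternately $1,2,1,\dots$. Theorem 1.4 gives embedded minimal hypersurfaces $\Sigma_m\cong M_m$. For large $m$, their volume is less than $2\pi^3+1$.

Cut $M_m$ along one $T$-orbit, outside the charts, over each arc that joins two different blocks. This produces $k$ connected pieces. A piece of color $i$ is invariant under $K_i$, which acts on it without fixed points, so the piece is Seifert fibered. We now find its base orbifold.

- Since $\xi_i$ is primitive, the quotient of (3.2) by $K_i$ is a truncated copy of $\mathcal S_{\beta_j}$. So each crossing contributes a four-holed sphere.
- Each arc between crossings contributes an annulus.
- If $\xi_i=(a,b)$, then $K_i$ acts on $(z_1,z_2)$ with weights $(-b,a)$. An arc ending on $\{y=0\}$ contributes a disk with a cone point of order $|b|$. An arc ending on $\{x=0\}$ contributes a disk with a cone point of order $|a|$.

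Thus a block of $\gamma+1$ crossings has an orientable base of genus $\gamma$. For an interior block, the base has four boundary circles and no cone points. For the first and last blocks, it has two boundary circles and two cone points. In all cases the orbifold Euler characteristic is negative.

On each cutting torus, the fibers from the two sides are orbits of $K_1$ and of $K_2$. Their intersection number is

$$|\det(\xi_1,\xi_2)|=2mn+m+n\neq0 .$$

Facts (a) and (b) now give assertions (1) and (2).

Since $\Sigma_m$ is irreducible and not Seifert fibered, fact (c) excludes a circle action. The isometry group of $\Sigma_m$ is a compact Lie group containing no circle, so it is finite. This proves (3).

The first piece has exceptional fibers of orders $m$ and $m+1$. By (a) and the uniqueness of the JSJ decomposition, the set of orders of exceptional fibers is a topological invariant of $\Sigma_m$. These orders are unbounded as $m\to\infty$, so infinitely many homeomorphism types occur. ∎

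**Remark 6.1.** For $k=2$, Section 5 can be bypassed. Take the Clifford hypersurfaces $N_1=\{|z_1|^2=\frac13\}$ and $N_2=\{|z_2|^2=\frac13\}$, which cross transversally along two orbits.

Their Jacobi operator is $\Delta+6$. The $T$-invariant eigenvalues of $-\Delta$ are $\frac32l(l+1)$, for integers $l\ge0$, and none of these equals $6$. So both hypersurfaces are nondegenerate.

The resulting $\Sigma_m$ is the union of two Seifert manifolds over an annulus. One has exceptional fibers of orders $m,m+1$, and the other has exceptional fibers of orders $n,n+1$.
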